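\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bga}{\boldsymbol{\gamma}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dkl}{D_{\mathrm{KL}}}
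\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\title{Gaussian Continuum Limits of Random Hives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hive is a concave function on the triangular lattice. We study a uniformly random hive whose discrete Hessian has period $n$ and a prescribed mean. For every nondegenerate mean Hessian we show that the deviation from the quadratic profile, divided by $n$, converges in law to a Gaussian field of membrane type. Its covariance is determined by the second derivative of the surface tension. We also show that the hive has a unique local limit, which has the same Gaussian behavior at large scales. The proofs rest on variational characterizations of the measure and of its covariance, and on a $\Gamma$-convergence argument for functions defined on a varying sequence of probability spaces.
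\end{abstract}

\maketitle

\section{Introduction}

\subsection{Aim and Relevance}
Hives were introduced by Knutson and Tao \cite{KT}. They describe the spectra of sums of Hermitian matrices, and volumes of polytopes of hives govern the law of those spectra when the summands are randomly rotated. As far as we know, the literature on large random hives stops at concentration and large deviations. Narayanan \cite{N} introduced the model with $n$-periodic Hessian and constructed its surface tension. Under a condition on the mean Hessian, he bounded the deviation from the quadratic profile by $n^{7/4+\veps}$. Narayanan and Sheffield \cite{NS} proved a large deviation principle in terms of the same surface tension, and with Tao \cite{NST} they bounded the variance by $o(n^4)$ for GUE boundary data. These works leave open whether the fluctuations of a random hive have a limit law. We settle this question for the periodic model, at every nondegenerate mean Hessian.

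Our main result, Theorem \ref{thm:main}, identifies the limit as a Gaussian field. We take the strategy from the work of Garc\'ia Trillos and Sanz-Alonso \cite{GTSA} on graph posteriors, which has two parts. The first is to characterize a Gibbs measure as the minimizer of a relative entropy functional. The second is to pass to the limit by $\Gamma$-convergence, in a topology that compares functions living on different measure spaces. In \cite{GTSA} the reference measure is Gaussian from the outset, whereas here Gaussianity is the conclusion. We therefore use the entropy functional to obtain the local limit, and we apply $\Gamma$-convergence to its second variation to obtain the fluctuations.

That second variation is the form of Helffer and Sj\"ostrand \cite{HS}. The idea of homogenizing it is due to Naddaf and Spencer \cite{NaSp}, who treated uniformly convex gradient fields. For those fields Armstrong and Wu \cite{AW} proved that the surface tension is $C^2$. Degenerate gradient interactions are studied in \cite{AWsos,BCS,Da,MaP}, Lipschitz constraints on the triangular lattice in \cite{OAI}, and uniformly convex functions of the Laplacian in \cite{Th}. None of these covers hives, whose interaction is a one-sided hard constraint on second differences. Our argument uses no random walk representation, correlation inequality or reflection positivity. Chessboard estimates are replaced by a consequence of Shearer's inequality and log-concavity (Lemma \ref{lem:marg}). Ellipticity is recovered from the pressure on the constraints (Lemma \ref{lem:coer}). Deformations that adapt to clusters of nearly saturated constraints go back to Richthammer \cite{Ri} and Mi\l o\'s and Peled \cite{MiP}.

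\subsection{Outline}
Section \ref{sec:models} defines the limiting field and the random hive. Section \ref{sec:var} gives the variational formulas and the notions of convergence, and shows that $\Gamma$-convergence forces a Gaussian limit. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}.

\subsection{Notation}
We identify the triangular lattice with $\Z^2$, with directions $\omega_1=(1,0)$, $\omega_2=(0,1)$, $\omega_3=(-1,-1)$. Put $\nabla_ih(x)=h(x+\omega_i)-h(x)$, $\nabla=(\nabla_1,\nabla_2)$, and
\[
\Delta=(\Delta_1,\Delta_2,\Delta_3):=(\nabla_2\nabla_3,\ \nabla_3\nabla_1,\ \nabla_1\nabla_2).
\]
The \emph{rhombus} $e=(x,i)$, of base $x$ and type $i$, consists of the four sites that enter $\Delta_eh:=\Delta_ih(x)$. It is connected for the nearest-neighbor adjacency of $\Z^2$. Since $\omega_1+\omega_2+\omega_3=0$, every second difference is a finite combination of nearby $\Delta_e$. For $p\in\R^3$, $q_p$ is the homogeneous quadratic with $\Delta q_p=p$. The symbol of $\Delta$ satisfies $|\hat\Delta(k)|\ge c|k|^2$ on $[-\pi,\pi]^2$ and $\hat\Delta(k)=-Q(k)+O(|k|^3)$, where
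\[
Q_i(k):=\prod_{j\ne i}(k\cdot\omega_j).
\]
We write $\T_n=(\Z/n\Z)^2$, $N=n^2$ and $\tau_x\phi=\phi(\cdot+x)$. For sites, $|x|$ is the maximum norm and $B_r=\{|x|\le r\}$. Differential entropy is denoted by $\Ent$. The constants $c,C>0$ may change from line to line and do not depend on $n$. All statements are for $n$ large.

\section{Continuum and Discrete Models}\label{sec:models}

\subsection{The Continuum Gaussian Field}
Let $a$ be a positive definite $3\times3$ matrix. We denote by $\bmu^a$ the law of the centered stationary Gaussian field $u$ on $\T=\R^2/\Z^2$ with zero spatial mean and
\[
\E|\hat u(k)|^2=\frac1{Q(k)\cdot aQ(k)},\qquad k\in2\pi\Z^2\setminus\{0\}.
\]
Its precision operator is elliptic of order four, and its samples are continuous.

\subsection{The Random Hive}
A \emph{hive} is a function $h:\Z^2\to\R$ with $\Delta_eh\ge0$ for all $e$. Given $s\in(0,\infty)^3$, we consider hives $h=q_s+\phi$, where $\phi:\T_n\to\R$ is defined modulo constants. The \emph{slack} of $e=(x,i)$ is $\xi_e:=s_i+\Delta_e\phi$, and we write $\xi(x)=s+\Delta\phi(x)$. These hives form the polytope
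\[
P_n(s):=\{\phi:\ \xi_e\ge0\text{ for all }e\}.
\]
Volumes are computed in the coordinates $\phi(0)=0$. We let $\bmu_n$ be the uniform law on $P_n(s)$. Taking the representative $\phi$ of mean zero, we define $u_n\in C(\T)$ as the piecewise linear function with
\[
u_n(x/n)=\phi(x)/n .
\]

It is convenient to soften the constraints. Set $M=e^{\sqrt n}$ and
\[
V(t)=e^{-Mt},\qquad H=\sum_eV(\xi_e),\qquad \bpi_n(d\phi)=\frac{e^{-H}d\phi}{Z_n(s)},\qquad \sigma_n=-\frac1N\log Z_n .
\]
The measure $\bpi_n$ is log-concave and translation invariant, and $\P,\E$ refer to it unless stated otherwise. The \emph{force} on $e$ is $f_e:=-V'(\xi_e)\ge0$. We will often use
\begin{equation}\label{eq:V}
V''(\xi_e)=Mf_e,\qquad f_e\xi_e\le1-(\xi_e)_-,\qquad V(t)+t\ge|t| .
\end{equation}

\begin{lemma}\label{lem:soft}
Locally uniformly in $s$, $Z_n(s)/\Vol P_n(s)\to1$ and $\|\bpi_n-\bmu_n\|_{TV}\to0$.
\end{lemma}
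\begin{proof}
The set $(1-n^{-3})P_n(s)$ carries a fraction $1-o(1)$ of the volume, and $H\to0$ uniformly on it. It remains to bound $Z_n$ from above. For $t\ge0$ we have $\{\min_e\xi_e\ge-t\}\subset(1+Ct)P_n(s)$. Hence, with $Y$ a standard exponential variable,
\[
Z_n\le\int\exp\bigl(-e^{-M\min_e\xi_e}\bigr)d\phi\le\Vol P_n(s)\ \E\max(1,Y)^{CN/M}=(1+o(1))\Vol P_n(s).\qedhere
\]
\end{proof}

From now on, the model of period $n$ has mean Hessian $s_n$, where $s_n\to s$. We drop the subscript when only one value of $n$ is involved.

\section{Variational Formulation and Topology}\label{sec:var}

\subsection{The Variational Formulation}
For bounded $\Phi$, the probability measure proportional to $e^{-\Phi}\bpi_n$ minimizes $\dkl(\bnu\|\bpi_n)+\int\Phi\,d\bnu$, and
\begin{equation}\label{eq:gibbs}
\min_{\bnu}\Bigl\{\dkl(\bnu\|\bpi_n)+\int\Phi\,d\bnu\Bigr\}=-\log\E e^{-\Phi}.
\end{equation}
We also need an infinitesimal version, in which $\bnu$ is the image of $\bpi_n$ under $\phi\mapsto\phi+tv(\phi)$.

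Write $\partial_y=\partial/\partial\phi(y)$ and $D=(\partial_y)_{y\in\T_n}$. A \emph{field of twist $p$} is a function $v(x,\phi)=q_p(x)+v'(x,\phi)$, where $v'$ is $n$-periodic in $x$, bounded, and in $H^1(\bpi_n)$ as a function of $\phi$. Fields of twist $0$ are called \emph{periodic}. With $Dv=(\partial_yv(x))_{x,y}$, define
\begin{gather*}
\En_x(v):=\E\Bigl[|Dv(x)|^2+M\sum_if_{(x,i)}|\Delta_iv(x)|^2\Bigr],\qquad \En(v):=\sum_{x\in\T_n}\En_x(v),\\
\B(v):=\E\Bigl[\tr(Dv\,Dv)+M\sum_ef_e(\Delta_ev)^2\Bigr],\qquad D^*v:=-\tr Dv-\sum_ef_e\Delta_ev .
\end{gather*}
Then $\B\le\En$, with equality when $Dv$ is symmetric. For periodic $v$, integration by parts gives $\E[G\,D^*v]=\E[DG\cdot v]$. Formulas of the following kind are classical \cite{HS,BBN}.

\begin{proposition}
For $v$ of twist $p$ and $G$ Lipschitz,
\begin{align}
\B(v)&=\Var(D^*v)+N\,p\cdot\sigma_n''(s)p,\label{eq:boch}\\
\Var G&=\sup\{2\E[DG\cdot v]-\En(v):\ v\text{ periodic}\},\label{eq:var}\\
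N\,p\cdot\sigma_n''(s)p&=\inf\{\En(v):\ v\text{ of twist }p\}.\label{eq:cell}
\end{align}
\end{proposition}
\begin{proof}
If $v'$ is Lipschitz and $t$ is small, a change of variables gives
\[
Z_n(s+tp)=\int\det(I+tDv)\exp\Bigl(-\sum_eV(\xi_e+t\Delta_ev)\Bigr)d\phi .
\]
Two derivatives of the logarithm at $t=0$ yield \eqref{eq:boch}. The identity extends to all fields by bounded approximation in $H^1(\bpi_n)$. It implies ``$\ge$'' in \eqref{eq:var} and ``$\le$'' in \eqref{eq:cell}. The functions $D^*D\Psi$, $\Psi\in C_c^\infty$, are dense among centered functions in $L^2(\bpi_n)$; see \cite{CFM}. Taking $v'=D\Psi$, for which $\B=\En$, gives the reverse inequalities.
\end{proof}

\subsection{Topology}
Laws of $\phi$ converge \emph{locally} if the laws of $(\xi(x))_{x\in\Z^2}$ converge in the product topology. A deterministic sequence $g_n:\T_n\to\R^3$ is \emph{slowly varying} if
\[
\sup_n\|g_n\|_{\ell^2}<\infty,\qquad\|\nabla g_n\|_{\ell^2}\to0 .
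\]
A \emph{Bloch sequence} is a sequence of complex fields with $v_n'(x,\phi)=e^{ik_n\cdot x}v_n'(0,\tau_x\phi)$, where $k_n\in\frac{2\pi}n\Z^2$ tends to $0$ and $v_n$ is periodic unless $k_n=0$. For such fields $\En_x(v_n)$ does not depend on $x$. Fields for different $n$ live on different probability spaces. As in the completion of the space $TL^2$ used in \cite{GTSA}, we compare them through joint laws: those of $\Delta v_n$ and local functions of $\phi$.

\subsection{Gamma Convergence}
We use the three usual requirements \cite{DM} in the following form.

\begin{definition}\label{def:gamma}
The energies \emph{$\Gamma$-converge} to a real symmetric matrix $a$ if the following hold.
\begin{enumerate}
\item Liminf inequality: every Bloch sequence with $\E\Delta v_n(0)\to p\in\mathbb C^3$ satisfies
\[\liminf_n\En_0(v_n)\ge\bar p\cdot ap.\]
\item Limsup inequality: let $\veps>0$ and let $h_n$ be deterministic fields with $\Delta h_n$ slowly varying. Then there are fields $v_n$ of the same twist with $\sup_n\E\|v_n-h_n\|^2_{\ell^2}<\infty$ and
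\[\limsup_n\Bigl(\B(v_n)-\sum_x\Delta h_n\cdot a\Delta h_n\Bigr)\le\veps.\]
\item Compactness: every field satisfies $\sum_e\|\Delta_ev\|^2_{L^{3/2}(\bpi_n)}\le C\En(v)$.
\end{enumerate}
\end{definition}

For $k\neq0$ let $\hat C(k)=N^{-1}\E|\sum_xe^{-ik\cdot x}\phi(x)|^2$. By \eqref{eq:var}, compactness alone gives
\begin{equation}\label{eq:BL}
\Var G\le C\sum_e\|\partial G/\partial\xi_e\|_\infty^2,\qquad\hat C(k)\le C|\hat\Delta(k)|^{-2}.
\end{equation}
For $g:\T_n\to\R^3$, with unitary Fourier transform $\hat g$, put
\[
X(g):=\sum_xg(x)\cdot\Delta\phi(x),\qquad
\V_n(g;a):=\sum_{k\ne0}\frac{|\overline{\hat g(k)}\cdot\hat\Delta(k)|^2}{\overline{\hat\Delta(k)}\cdot a\hat\Delta(k)} .
\]

\begin{proposition}[Gaussianity of the limit]\label{prop:gauss}
Suppose that the energies $\Gamma$-converge to $a$ along a subsequence. Then $a$ is positive definite. Along that subsequence $\sigma_n''(s_n)\to a$ and, for every slowly varying $g_n$ and $t\in\R$,
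\begin{equation}\label{eq:clt}
\E e^{itX(g_n)}-e^{-t^2\V_n(g_n;a)/2}\to0 .
\end{equation}
\end{proposition}
\begin{proof}
Since $\En$ is convex, we may average competitors in \eqref{eq:cell} over translations. They become Bloch fields with $k=0$, so $\liminf p\cdot\sigma_n''p\ge p\cdot ap$. The reverse bound follows from \eqref{eq:boch} and the limsup inequality with $h_n=q_p/n$. Compactness and \eqref{eq:cell} give $a\ge cI$.

Next apply \eqref{eq:var} to the real and imaginary parts of a Fourier coefficient. Averaging $e^{ik\cdot z}v(x-z,\tau_z\phi)$ over $z$ gives
\[
\hat C(k)=\sup|\E v(0)|^2/\En_0(v),
\]
where the supremum is over periodic fields with $v(x,\phi)=e^{ik\cdot x}v(0,\tau_x\phi)$. For these, $\E\Delta v(0)=\hat\Delta(k)\E v(0)$. Normalize this vector to length one and apply the liminf inequality. We obtain $\limsup\hat C(k_n)\,\overline{\hat\Delta(k_n)}\cdot a\hat\Delta(k_n)\le1$ whenever $k_n\to0$.

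Write $X=X(g_n)$ and $\V=\V_n(g_n;a)$. The variable $X$ is centered, distinct Fourier modes are uncorrelated, and $\hat g_n$ concentrates at $k=0$. Together with \eqref{eq:BL} this yields $\E X^2\le\V+o(1)$.

Let $h_n$ be a periodic solution of $\Delta^*a\Delta h_n=\Delta^*g_n$. By Fourier transform, $\Delta h_n$ is slowly varying and $\sum g_n\cdot\Delta h_n=\sum\Delta h_n\cdot a\Delta h_n=\V$. Take $v_n$ from the limsup inequality. Then
\[
DX\cdot v_n-\V=\langle\Delta^*g_n,v_n-h_n\rangle\to0\quad\text{in }L^2(\bpi_n),
\]
and $\E(D^*v_n)^2\le\V+\veps+o(1)$ by \eqref{eq:boch}. Expanding the square, $\E(X-D^*v_n)^2\le\veps+o(1)$. Moreover $\E[e^{itX}D^*v_n]=it\,\E[e^{itX}DX\cdot v_n]$. As $\veps$ is arbitrary, $\psi_n(t)=\E e^{itX}$ satisfies $\psi_n'+t\V\psi_n\to0$ locally uniformly. Integrating, as in Stein's method, gives \eqref{eq:clt}.
\end{proof}

\section{Main Results}\label{sec:main}

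\begin{assumption}\label{ass}
The mean Hessians satisfy $s_n\to s\in(0,\infty)^3$.
\end{assumption}

The first theorem describes the hive at the scale of the lattice. For constant $s_n$, its first item is due to Narayanan \cite{N}.

\begin{theorem}\label{thm:local}
Under Assumption \ref{ass} the following hold.
\begin{enumerate}
\item (Surface tension.) $-N^{-1}\log\Vol P_n(s_n)$ converges to a number $\sigma(s)$.
\item (Local limit.) $\bmu_n$ converges locally to a stationary ergodic law $\bga_s$ that depends only on $s$.
\item (Stability.) If $\dkl(\bnu_n\|\bmu_n)=o(N)$, then the average of $\bnu_n$ over translations converges locally to $\bga_s$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Continuum limit of hives]\label{thm:main}
The function $\sigma$ is $C^2$ on $(0,\infty)^3$, and $a:=\sigma''(s)$ is positive definite. Under Assumption \ref{ass} the following hold.
\begin{enumerate}
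\item The law of $u_n$ under $\bmu_n$ converges weakly on $C(\T)$ to $\bmu^a$.
\item The limit \eqref{eq:clt} holds under $\bmu_n$ for every slowly varying $g_n$.
\item Let $g\in C_c^\infty(\R^2;\R^3)$. Under $\bga_s$, as $\veps\to0$, the variable $\veps\sum_xg(\veps x)\cdot(\xi(x)-s)$ converges in law to a centered Gaussian with variance
\begin{equation}\label{eq:plane}
\frac1{(2\pi)^2}\int_{\R^2}\frac{|\hat g(k)\cdot Q(k)|^2}{Q(k)\cdot aQ(k)}\,dk,\qquad \hat g(k)=\int g(x)e^{-ik\cdot x}dx .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
In particular $\|\phi\|_\infty/n$ has a nondegenerate limit law. In the language of \cite{GTSA}, the law of $u_n$ is a prior that encodes only concavity. If $\Phi$ is continuous and bounded below on $C(\T)$, the posteriors with likelihood $e^{-\Phi}$ converge to the posterior with Gaussian prior $\bmu^a$. This includes pointwise observations.
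\end{remark}

\begin{remark}
We do not treat hives in a triangle with prescribed boundary values. We obtain neither a formula for $\sigma$ nor a rate of convergence.
\end{remark}

\section{Proofs of Main Results}\label{sec:proofs}

\subsection{Auxiliary Results}
We use the following published facts.
\begin{itemize}
\item[(F1)] Marginals of log-concave laws are log-concave. A seminorm of a log-concave vector has exponential tails on the scale of its mean \cite{BGVV}.
\item[(F2)] If $Y$ is log-concave and $\E|Y-y_0|\le\rho$, then $\E|G-\E G|^j\le C\rho^j\E|DG|^j$ for $G=G(Y)$ and $j=1,2$, with $C$ universal \cite{KLS,BGVV}.
\item[(F3)] A log-concave density on $\R^m$ is at most $e^{m-\Ent}$ \cite{BM}. Log-concave densities that converge weakly to a density converge in $L^1$ \cite{CS}.
\item[(F4)] The Brenier map between smooth positive densities on $\R^m$ is a smooth diffeomorphism \cite{CF}.
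\item[(F5)] Call $x,y$ $*$-adjacent if $|x-y|=1$, and let $A\subset\Z^2$ be finite and $*$-connected. The sites of the infinite component of $\Z^2\setminus A$ that are $*$-adjacent to $A$ form a connected set $\partial A$ \cite{Ti}.
\end{itemize}

\begin{lemma}[Marginals]\label{lem:marg}
\leavevmode
\begin{enumerate}
\item Any linearly independent family of integer linear forms in $(\phi(x))_{x\in A}$ that vanish on constants has joint entropy at least $-C|A|$.
\item The pressures $\bar f_e:=\E f_e$ are at most $C$. If $S$ is a family of disjoint rhombi, the density of $(\xi_e)_{e\in S}$ is at most $\prod_{e\in S}Ce^{-V(\xi_e)-\bar f_e\xi_e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\theta=\phi+U \bmod 1$, with $U$ an independent uniform constant. This is a stationary element of $(\R/\Z)^{\T_n}$. Its density is $Z_n^{-1}\sum_je^{-H(\phi+j)}$, the sum being over integer functions $j$ with $j(0)=0$. The map $j\mapsto\Delta j$ is injective, and $\sum_e\xi_e$ is a constant of order $N$. By \eqref{eq:V} the sum is therefore at most $e^{CN}\prod_e\sum_{l\in\Z}e^{-|\xi_e+l|}\le C^N$. Integration over a small cube gives $Z_n\ge c^N$.

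Thus $\theta$ has relative entropy at most $CN$ with respect to Haar measure. The translates of $A$ cover every site $|A|$ times, so Shearer's inequality \cite{MT} bounds the relative entropy of $\theta|_A$ by $C|A|$. The given forms map Haar measure to Haar measure. Hence their values modulo $1$ have entropy at least $-C|A|$. Reduction modulo $1$ does not increase entropy, which proves (1).

(2) Integration by parts gives $N-1=\E[DH\cdot\phi]=\sum_{e=(x,i)}\E[f_e(s_i-\xi_e)]$. By \eqref{eq:V} and stationarity, $\bar f_e\le C$.

By Pr\'ekopa's theorem, the density of $\xi_S$ is $\exp(-\sum_SV(\xi_e)-W(\xi_S))$ with $W$ finite and convex. Part (1) and $\E V(\xi_e)=\bar f_e/M$ give $\E W\ge-C|S|$. Integration by parts gives
\[
\E\,\partial_eW=\bar f_e,\qquad\E[DW\cdot\xi_S]=|S|+\sum_S\E f_e\xi_e\le2|S| .
\]
Now take expectations in $W(t)\ge W(\xi_S)+DW(\xi_S)\cdot(t-\xi_S)$. The result is $W(t)\ge\sum_S\bar f_et_e-C|S|$.
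\end{proof}

The rhombi can be colored with a bounded number $m$ of colors so that rhombi of one color are disjoint. By H\"older's inequality, for any family $S$ and any functions $F_e\ge0$,
\begin{equation}\label{eq:prod}
\E\prod_{e\in S}F_e(\xi_e)\le\prod_{e\in S}\Bigl(C\int F_e(t)^me^{-V(t)-\bar f_et}dt\Bigr)^{1/m}.
\end{equation}
In particular $\P(\xi_e<t\text{ for all }e\in S)\le(Ct)^{|S|/m}$ for $t\ge1/M$. We fix $\delta<\frac12\min_is_i$ so small that $(2C\delta)^{1/m}$ is below the absolute constants required in the counting arguments below. We also have $\E(\xi_e)_-\le C$ and $\E\xi(x)=s$, so $\xi_e$ has exponential tails by (F1).

Given $K\ge1$, put $\kappa=e^{-C_0K}$, with $C_0$ large, and $\ell=\lfloor r^{1/5}\rfloor$. For $r\le n/10$, let $\G_r$ be the event that
\begin{itemize}
\item[(G1)] $e^{-\ell}\le\xi_e\le\ell$ for all $e$ based in $B_{2r}$;
\item[(G2)] in every translate of $B_\ell$ inside $B_{2r}$, at least half of the rhombi of each type have $\xi_e\ge\delta$;
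\item[(G3)] $|\nabla\phi(x)-\nabla\phi(0)|\le K(|x|+\kappa r)$ for all $x\in B_r$.
\end{itemize}
Its translate to $z$ is $\G_r(z)$. The radius $r$ is always large in terms of $K$. A \emph{logarithmic cutoff} between radii $r'\ll r''$ is a function $\eta$ with values in $[0,1]$, equal to $1$ on $B_{r'}$ and to $0$ off $B_{r''}$, with $|\nabla^j\eta(x)|\le C|x|^{-j}/\log(r''/r')$ for $j=1,2$.

\begin{lemma}[Flattening]\label{lem:flat}
For $\phi\in\G_r$ there is $\phi^*$, equal to $\phi$ off $B_r$, whose slacks satisfy $\xi^*(x)=s$ on $B_{\kappa r}$ and $e^{-\ell}/2\le\xi_e^*\le r^C$ for all $e$ meeting $B_r$.
\end{lemma}
\begin{proof}
We work on $B_{2r}$ and subtract an affine function so that $\phi(0)=0$ and $\nabla\phi(0)=0$. Let $\bar\phi(x)$ be the average of $\phi$ over $x+B_\ell$. On $B_{r+3}$, (G1) and (G2) give $s+\Delta\bar\phi\ge\delta/2$ and $|\bar\phi-\phi|\le C\ell^3$.

Let $\eta$ be a logarithmic cutoff between $2\kappa r$ and $r/4$, and set $\tilde\phi=(1-\eta)\bar\phi$. Where $\eta$ varies, (G3) gives $|\nabla\bar\phi|\le CK|x|$ and $|\bar\phi|\le CK|x|^2$. Hence
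\[
s+\Delta\tilde\phi=\eta s+(1-\eta)(s+\Delta\bar\phi)+O(1/C_0)\ge\delta/4 .
\]
Finally let $\lambda(x)=\exp(-\veps(|x|-r/3)_+)$ with $\veps=c\delta\ell^{-3}$, and put $\phi^*=\phi+1_{B_r}\lambda(\tilde\phi-\phi)$. Where $\lambda$ varies we have $|\tilde\phi-\phi|\le C\ell^3$. So on rhombi meeting $B_r$,
\[
\xi^*=(1-\lambda)\xi+\lambda(s+\Delta\tilde\phi)+O(\veps\lambda\ell^3)+O(\ell^3e^{-\veps r/2}).
\]
For small $c$ the first error is at most $\lambda\delta/8$. The second is $o(e^{-\ell})$, because $\veps r\ge c\delta\ell^2$.
\end{proof}

For a box $B$, let $\E^B,\P^B$ denote conditioning on $\phi$ outside $B$, and let $D_B=(\partial_y)_{y\in B}$.

\begin{lemma}[Conditional estimates]\label{lem:cond}
Let $B=B_r$, and fix an outside configuration with $\P^B(\G_r)>0$.
\begin{enumerate}
\item $\E^B|F-\E^BF|^2\le r^C\,\E^B|D_BF|^2$.
\item $\E^B[f_e|F|]\le r^C\bigl(\E^B[|F|^2+|D_BF|^2]\bigr)^{1/2}$ for $e$ based in $B_{\kappa r}$.
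\item $|w|\le r^C\sum_e|\Delta_ew|\,\E^Bf_e$ for every deterministic $w$ supported in $B$.
\item If $r$ is fixed, $n$ is large and $e$ is based in $B_5$, then $\E^Bf_e\ge c_r$ and
\begin{equation}\label{eq:L1}
\E^B[|F|1_{\G_r}]\le C_r\,\E^B\bigl[|D_BF|+f_e|F|\bigr].
\end{equation}
\end{enumerate}
Parts (1) and (2) also hold without conditioning, with $r=n$ and any $e$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:flat} provides a fixed $\phi^*$ with the given outside values. Without conditioning, take $\phi^*=0$. In this proof, sums run over rhombi meeting $B$. By \eqref{eq:V},
\[
D_BH\cdot(\phi-\phi^*)=\sum f_e(\xi^*_e-\xi_e)\ge\sum\bigl(f_e\xi_e^*+(\xi_e)_-\bigr)-Cr^2 .
\]
Apply the divergence theorem to $|F|(\phi-\phi^*)e^{-H}$ on a convex set $\mathcal K\ni\phi^*$. The boundary term is nonnegative, so
\begin{equation}\label{eq:trace}
\E^B\Bigl[1_{\mathcal K}|F|\sum\bigl(f_e\xi^*_e+(\xi_e)_-\bigr)\Bigr]\le\E^B\bigl[1_{\mathcal K}\bigl(Cr^2|F|+|\phi-\phi^*||D_BF|\bigr)\bigr].
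\end{equation}
Take $F=1$ and $\mathcal K$ the whole space. Since $\sum\xi_e=\sum\xi_e^*$, we get $\E^B\sum|\xi_e|\le r^C$. Therefore $\rho:=\E^B|\phi-\phi^*|\le r^C$. Now (1) follows from (F2), and (2) follows from \eqref{eq:trace} and (F1).

For (3), let $G$ be $w\cdot(\phi-\phi^*)/(2\rho|w|)$ truncated to $[-1,1]$. By Markov's inequality and integration by parts,
\[
|w|/(4\rho)\le\E^B[w\cdot DG]=\E^B[G\,w\cdot DH]\le\sum|\Delta_ew|\,\E^Bf_e .
\]

For (4), we first saturate $e$ and no other rhombus. By lattice symmetry it suffices to construct the perturbation for $e=(0,3)$. Let $\alpha$ take the values $2,-1,-1$ at $0,1,2$ and vanish elsewhere. There is a finitely supported $w_0$ with $\Delta_3w_0(x)=-\alpha(x_1)\alpha(x_2)/4$. This equals $-1$ at $x=0$ and is at least $-1/4$ elsewhere.

Let $s'$ be $s$ with its third entry replaced by a small $t>0$. Let $\eta$ be a logarithmic cutoff with a large fixed ratio of radii, equal to $1$ near the support of $w_0$. Then $\phi^*+\eta q_{s'-s}+tw_0$ has slack $0$ at $e$ and slack at least $c_r$ on all other rhombi meeting $B$. In a ball of radius $c_r'$ around this configuration, each of the other rhombi has weight $e^{-V}\ge e^{-1}$. Also $\int_{-c}^c(-V')e^{-V}\to1$ for fixed $c>0$. The conditional partition function is at most $C_r$, by \eqref{eq:V} and $\sum\xi_e=\sum\xi^*_e$. Hence
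\[
\E^B[1_{\mathcal K}f_e]\ge c_r,\qquad\mathcal K:=\{\xi_{e'}\ge-1\text{ for all }e'\text{ meeting }B\}.
\]
The set $\mathcal K$ is convex, contains $\G_r$, and has diameter at most $C_r$. Let $\bar F$ be the conditional mean of $F$ on $\mathcal K$. By (F2) and \eqref{eq:trace}, $\E^B[1_{\mathcal K}(1+f_e)|F-\bar F|]\le C_r\E^B|D_BF|$. Consequently $c_r|\bar F|\le\E^B[f_e|F|]+C_r\E^B|D_BF|$, and \eqref{eq:L1} follows.
\end{proof}

\begin{lemma}[Peierls estimate]\label{lem:peierls}
We have $\bar f_e\ge c$. Moreover, $K$ can be fixed so that, for all large $r\le n/10$ and all sets $S$ of sites at mutual distances above $5r$,
\[
\P\bigl(\G_r(z)\text{ fails for every }z\in S\bigr)\le e^{-c\ell|S|}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:prod} and the exponential tails of $\xi_e$, (G1) and (G2) fail with probability at most $Cr^2e^{-c\ell}$. Morrey's inequality gives $\E\max_{B_t}|\nabla\phi-\nabla\phi(0)|^4\le Ct^4$. Apply this at the $O(K)$ dyadic scales between $\kappa r$ and $r$. It shows that (G3) fails with probability at most $CK^{-3}$. So $\P(\G_r)\ge1/2$ for some fixed $K$ and $r$, and Lemma \ref{lem:cond}(4) yields $\bar f_e\ge c$.

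We now choose $K$ anew. If $\G_r$ fails, then one of at most $Cr^2$ events of the following kinds occurs.
\begin{itemize}
\item A given slack lies outside $[e^{-\ell},\ell]$. Since $\bar f_e\ge c$ and $e^{-\ell}\ge1/M$, \eqref{eq:prod} bounds the probability by $Ce^{-c\ell}$.
\item A given window violates (G2). Summing over the offending subsets, \eqref{eq:prod} gives $e^{-\ell^2}$, by the choice of $\delta$.
\item A given $x$ violates (G3). Then $\sum|\xi_e|\ge cK(|x|+\kappa r)-C|x|$, where the sum is over a fixed family of at most $C|x|$ rhombi along a path from $0$ to $x$. Using \eqref{eq:prod} with $F_e(t)=e^{c|t|}$ gives $e^{-\kappa r}$, provided $K$ is large.
\end{itemize}
For distinct $z\in S$ these events involve distinct rhombi. The bounds from \eqref{eq:prod} therefore multiply.
\end{proof}

\begin{lemma}[Coercivity]\label{lem:coer}
Every field satisfies $\sum_e\|\Delta_ev\|_{L^{3/2}(\bpi_n)}^2\le C\En(v)$.
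\end{lemma}
\begin{proof}
\emph{Step 1: regular scales.} Fix a large $r_0$. Let $B=B_r$ with $r_0\ll r\le n/10$. Call $z\in B_{\kappa r}$ \emph{firm} if $\P^B(\G_{r_0}(z))\ge1/2$. This depends only on the configuration outside $B$. Apply Lemma \ref{lem:cond}(4) in $z+B_{r_0}$ and use the tower property. For firm $z$ we get
\begin{equation}\label{eq:firm}
\E^Bf_e\ge c\quad\text{for all $e$ based in }z+B_5 .
\end{equation}
Let $A$ consist of the origin and all sites joined to it by $*$-paths of sites that are not firm. Call $r$ \emph{regular} if $\P^B(\G_r)>0$ and $A\subset B_{\kappa r/2}$.

Suppose that $A\not\subset B_{\kappa r/2}$. Follow a $*$-path out of this box and record successive last exits from boxes of radius $5r_0$. We obtain $j=\lfloor cr/r_0\rfloor$ sites that are not firm, at mutual distances above $5r_0$. There are at most $(Cr_0)^j$ possible sequences of sites.

If no site of a given sequence is firm, then with $\P^B$-probability at least $1/3$ a quarter of the events $\G_{r_0}(z)$ fail. By Lemma \ref{lem:peierls}, the probability that no site of the sequence is firm is thus at most $3\cdot2^j\exp(-cr_0^{1/5}j/4)$. For large $r_0$ we conclude that
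\begin{equation}\label{eq:reg}
\P(r\text{ is not regular})\le Ce^{-cr^{1/5}}.
\end{equation}

\emph{Step 2: the estimate at a regular scale.} Fix an outside configuration for which $r$ is regular. Let $\mathsf e^2$ be $\sum_{x\in B}\En_x(v)$ computed with $\E^B$ in place of $\E$, and let $\bar v=\E^Bv$. By Lemma \ref{lem:cond}(1),
\begin{equation}\label{eq:vbar}
\E^B\sum_{x\in B}|v(x)-\bar v(x)|^2\le r^C\mathsf e^2 .
\end{equation}
For $e$ based in $B_{\kappa r}$, Lemma \ref{lem:cond}(2) gives $\E^Bf_e\le r^C$ and
\begin{equation}\label{eq:force}
|\Delta_e\bar v|\,\E^Bf_e\le\E^B[f_e|\Delta_ev|]+\E^B[f_e|\Delta_e(v-\bar v)|]\le r^C\mathsf e .
\end{equation}
The first term was bounded by the Cauchy--Schwarz inequality and the definition of $\En_x$.

The sites of $\partial A$ are firm. By \eqref{eq:firm} and \eqref{eq:force}, $|\Delta\bar v|\le r^C\mathsf e$ on $\partial A+B_5$. Since $\partial A$ is connected by (F5), there is a single affine function $l$ with $|\bar v-l|\le r^C\mathsf e$ on $\partial A+B_2$.

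Let $\hat A$ be the complement of the infinite component of $\Z^2\setminus A$, and put $w=(\bar v-l)1_{\hat A}$. A rhombus inside $\hat A$ has $\Delta_ew=\Delta_e\bar v$. A rhombus that meets both $\hat A$ and its complement contains a site of $\partial A$, so it has $|\Delta_ew|\le r^C\mathsf e$. Lemma \ref{lem:cond}(3) and \eqref{eq:force} now give $|w|\le r^C\mathsf e$. Each rhombus based at $0$ lies in $\hat A$ or meets $\partial A$. Hence $|\Delta\bar v(0)|\le r^C\mathsf e$, and with \eqref{eq:vbar},
\begin{equation}\label{eq:local}
\E^B|\Delta v(0)|^2\le r^C\mathsf e^2 .
\end{equation}
Without conditioning, \eqref{eq:vbar}, \eqref{eq:force} and $\bar f_e\ge c$ directly give $\E|\Delta v(0)|^2\le n^C\En(v)$.

\emph{Step 3: summation.} Decompose according to the smallest regular dyadic scale above a large constant, if there is one. H\"older's inequality, \eqref{eq:reg} and \eqref{eq:local} yield
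\[
\|\Delta v(0)\|_{L^{3/2}}\le C\sum_{r\text{ dyadic}}e^{-cr^{1/5}}\Bigl(\sum_{x\in B_r}\En_x(v)\Bigr)^{1/2}+Ce^{-cn^{1/5}}\En(v)^{1/2}.
\]
Square this inequality and sum over its translates.
\end{proof}

We finally adapt deterministic functions to the nearly saturated constraints. Call $e$ \emph{tight} if $\xi_e<\delta$. A periodic set of rhombi partitions $\Z^2$ into \emph{clusters}, by joining the four sites of each of its members. Let $m_x$ be one plus the size of the tight cluster of $x$, truncated at $n$. By \eqref{eq:prod} and a count of lattice animals,
\begin{equation}\label{eq:tail}
\P(m_x>t)\le Ce^{-ct}.
\end{equation}
The same holds with the threshold $2\delta$ in place of $\delta$.

Fix a smooth $b:\R\to[0,1]$ with $b=1$ on $(-\infty,\delta/2]$ and $b=0$ on $[\delta,\infty)$. Given $\phi$, open each rhombus of $\T_n$ independently with probability $b(\xi_e)$, and write $\E_b$ for the expectation. Let $P_{\mathcal C}$ be the least squares projection onto affine functions on the open cluster $\mathcal C$. If $|\mathcal C|>n/10$, let it be the identity instead. Define
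\[
\Pi h(x):=\E_b\bigl[P_{\mathcal C(x)}h(x)\bigr].
\]
The operator $\Pi$ is linear, smooth in $\phi$, fixes affine functions, and preserves twists.

\begin{lemma}[Adapted fields]\label{lem:Pi}
For every deterministic field $h$,
\begin{gather}
|\Pi h(x)-h(x)|+|D\Pi h(x)|\le m_x^C\max_{|z-x|\le Cm_x}|\Delta h(z)|,\label{eq:Pi1}\\
\E|\Pi h(x)-h(x)|^2+\En_x(\Pi h)\le C\sum_{z\in\Z^2}e^{-c|z-x|}|\Delta h(z)|^2 .\label{eq:Pi2}
\end{gather}
\end{lemma}
\begin{proof}
Taylor's formula bounds $|P_{\mathcal C(x)}h(x)-h(x)|$ by the right side of \eqref{eq:Pi1}. The derivative of $\Pi h(x)$ in $\xi_e$ is $b'(\xi_e)$ times the mean effect of opening $e$. It vanishes unless $e$ lies in the tight cluster of $x$. This proves \eqref{eq:Pi1}.

In view of \eqref{eq:tail}, only the terms $Mf_e|\Delta_e\Pi h|^2$ remain. If $\xi_e>\delta/2$, then $Mf_e\le M^2e^{-M\delta/2}\to0$. If $\xi_e\le\delta/2$, then $e$ is open, and $\Delta_e\Pi h=0$ unless $m_x>n/10$. Lemma \ref{lem:marg} gives $\|f_e\|_{L^2}\le CM$, so
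\begin{equation}\label{eq:negl}
\E\bigl[Mf_e1_{\{m_x>n/10\}}\bigr]\le CM^2e^{-cn}\le e^{-cn/2}.\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Main Results}

\subsubsection{Proof of Theorem \ref{thm:local}}
Let $g$ be a smooth, bounded, Lipschitz function of finitely many slacks, and let $G=N^{-1}\sum_xg\circ\tau_x$.

\begin{proof}[Stability of near minimizers]
We claim that for every $\veps>0$ there is $\veps'>0$ such that, for large $n$,
\begin{equation}\label{eq:stab}
\dkl(\bnu\|\bpi_n)\le\veps'N\quad\Longrightarrow\quad\Bigl|\int G\,d\bnu-\E G\Bigr|\le\veps .
\end{equation}
Consider first $\bnu_t\propto e^{tNG}\bpi_n$ with $|t|\le1$. Its relative entropy is at most $C|t|N$. Let $\phi\mapsto\phi+v(\phi)$ be the Brenier map from $\bpi_n$ to $\bnu_t$ on the space of mean-zero functions. It is smooth by (F4), and $Dv$ is symmetric with eigenvalues $\lambda_j>-1$.

We have $\E[DH\cdot v]=\E\tr Dv$. This follows by a cutoff argument, since $v,DH\in L^2(\bpi_n)$ and $\tr Dv$ is bounded below. As in \cite{CE}, the change of variables formula then gives
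\[
\dkl(\bnu_t\|\bpi_n)=\E\sum_j\bigl(\lambda_j-\log(1+\lambda_j)\bigr)+\E\sum_eV(\xi_e)\bigl(e^{-M\Delta_ev}-1+M\Delta_ev\bigr).
\]
Use $\lambda-\log(1+\lambda)\ge c\min(\lambda^2,|\lambda|)$ and $e^{-y}-1+y\ge|y|-1$. We obtain
\[
\E\sum_j|\lambda_j|+\E\sum_ef_e|\Delta_ev|\le CN\bigl(|t|^{1/2}+1/M\bigr).
\]
The matrix $J=((Dv)^2)^{1/2}$ has trace $\sum|\lambda_j|$, and $2|\partial_yv(x)|\le J_{xx}+J_{yy}$. So \eqref{eq:L1}, applied to $F=\Delta_ev$ and summed over translates, gives
\[
N^{-1}\sum_x\E\bigl[|\Delta v(x)|1_{\G_r(x)}\bigr]\le C_r\bigl(|t|^{1/2}+1/M\bigr).
\]
It follows that $|\int G\,d\bnu_t-\E G|\le C\P(\G_r^c)+C_r(|t|^{1/2}+1/M)$. Choose $r$ and then $t_0$ so that this is at most $\veps/2$ for $|t|\le t_0$. Integration in $t$ gives $\log\E e^{\pm t_0N(G-\E G)}\le t_0N\veps/2$. Now \eqref{eq:gibbs} yields \eqref{eq:stab} with $\veps'=t_0\veps/2$.

The claim also holds with $\bmu_n$ in place of $\bpi_n$. Indeed, push a law $\bnu$ on $P_n(s)$ forward by $\phi\mapsto(1-1/n)\phi$. This changes $\int G\,d\bnu$ by $O(1/n)$. By Lemma \ref{lem:soft}, the new law has relative entropy $\dkl(\bnu\|\bmu_n)+o(N)$ with respect to $\bpi_n$.
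\end{proof}

\begin{proof}[Comparison of different periods]
Let $s_n\to s$ and $s'_n\to s$, and fix a small $t>0$. Lemma \ref{lem:coer} gives \eqref{eq:BL}, so $\E|\nabla\phi(x)|^2\le C\log n$. By (F1) and Lemma \ref{lem:soft}, the event $\max|\nabla\phi|\le n^{0.1}$ has $\bmu_n$-probability $1-o(1)$. Condition $\bmu_n$ on this event, and view $\phi$ as a function on $[0,n)^2$ with $\phi(0)=0$.

Take a function $\beta$ on this square with values in $[n^{-2},1-t]$ and $|\nabla^j\beta|\le Cn^{-0.9j}$ for $j=1,2$. We require $\beta=n^{-2}$ within distance $3$ of the boundary, and $\beta=1-t$ beyond distance $n^{0.9}$. Then $\Delta(\beta\phi)=\beta\Delta\phi+O(n^{-0.7})$, and $\beta\phi=o(1)$ within distance $3$ of the boundary. Multiplication by $\beta$ lowers the entropy by at most $CtN$.

For $n'\gg n$, pack $\T_{n'}$ with independent copies of $\beta\phi$, each shifted by an independent uniform constant in $[-c,c]$. Give the remaining sites independent uniform values in $[-c,c]$. For small $c$ and large $n$, the resulting law $\bnu$ is supported on $P_{n'}(s'_{n'})$. If $\bmu'_{n'}$ is the uniform law there, an entropy count gives
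\[
0\le(n')^{-2}\dkl(\bnu\|\bmu'_{n'})\le\sigma_n(s_n)-\sigma_{n'}(s'_{n'})+Ct .
\]
Thus $\limsup\sigma_n(s_n')\le\liminf\sigma_n(s_n)$ for any two such sequences. These numbers are bounded, by the proof of Lemma \ref{lem:marg}. This proves item (1).

The relative entropy per site above is therefore at most $Ct$ for large $n$ and $n'$. Also, the spatial average of $g$ under $\bnu$ is within $Ct$ of $\int g\,d\bmu_n$. Since $t$ is arbitrary, \eqref{eq:stab} shows that $\int g\,d\bmu_n$ and $\int g\,d\bmu_n'$ converge to a common limit. The slacks are tight, so the local limit $\bga_s$ exists.

By \eqref{eq:BL}, the average of $g\circ\tau_x$ over $B_R$ has variance at most $CR^{-2}$ under $\bga_s$. Hence $\bga_s$ is ergodic, which completes item (2). Item (3) follows from \eqref{eq:stab}.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}
We show that every subsequence has a further subsequence along which the energies $\Gamma$-converge. We then identify the limit.

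For large $R$ let $\Lambda=B_R$ and $\Lambda^\circ=B_{R-\sqrt R}$. Let $\F$ be the $\sigma$-algebra generated by $\phi|_\Lambda$ modulo affine functions. Put $D^\circ=(1_{B_{R-3}}(y)\partial_y)_y$. By the Markov property, $D^\circ$ commutes with $\E[\,\cdot\,|\F]$. The event
\[
\Omega_R:=\{m_x\le\log^2R\text{ for all }x\in\Lambda^\circ\}
\]
belongs to $\F$. A \emph{corrector} is an $\F$-measurable periodic field $\chi$ that vanishes for $x\notin\Lambda^\circ$ and for $\phi\notin\Omega_R$. With $\langle\cdot\rangle$ the average over $x\in\Lambda$, define
\begin{equation}\label{eq:A}
A_{R,n}(p):=\inf_\chi\E\Bigl\langle|D\Pi q_p+D^\circ\chi|^2+M\sum_if_{(x,i)}|\Delta_i(\Pi q_p+\chi)|^2+R^{-4}|\chi|^2\Bigr\rangle .
\end{equation}
Correctors form a linear space, so $A_{R,n}$ is a quadratic form. Complex $p$ and $\chi$ give its Hermitian extension. By \eqref{eq:Pi2}, $0\le A_{R,n}\le C$. Pass to a subsequence along which $A_{R,n}\to A_R$ for every integer $R$. Let $a$ be a limit point of $A_R$ as $R\to\infty$.

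\medskip
\textbf{Compactness:} This is Lemma \ref{lem:coer}.

\medskip
\textbf{Liminf inequality:} Let $v_n$ be a Bloch sequence with $\E\Delta v_n(0)\to p$. We may assume that $\En_0(v_n)\to E<\infty$. We show that
\begin{equation}\label{eq:goal}
\limsup_{R\to\infty}A_R(p)\le E .
\end{equation}
In this part, $o(1)$ refers to the limit $n\to\infty$ followed by $R\to\infty$, and $\|\cdot\|_j$ is the normalized $\ell^j(\Lambda)$ norm. Let $P_\Lambda$ be the least squares projection onto affine functions on $\Lambda$, and set
\[
w:=\E\bigl[(I-P_\Lambda)(v_n-q_p)\,\big|\,\F\bigr].
\]
The operator $I-P_\Lambda$ is a contraction, and $f_e$ is $\F$-measurable for $e\subset\Lambda$. So Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\E\langle|D^\circ w|^2\rangle+\frac M{|\Lambda|}\sum_{e\subset\Lambda}\E f_e|\Delta_e(q_p+w)|^2\le\En_0(v_n).
\end{equation}
By compactness, $\|\Delta v_n(0)\|_{L^{3/2}}\le C$. Hence $Y:=\|\nabla^2w\|_{3/2}$ satisfies $\E Y^{3/2}\le C$.

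\emph{Step 1: $R^{-2}\E\|w\|_2=o(1)$.} Along a subsequence, $(\Delta v_n(x))_x$ converges in law to a field $\Delta v$ in $L^{3/2}$ with mean $p$. It is stationary because $k_n\to0$. Let $p_R=\langle\Delta v\rangle$ and $p_{R,n}=\langle\Delta v_n\rangle$.

By the ergodic theorem, $p_R$ converges in $L^1$ to an invariant vector $p_\infty$ of mean $p$. Moreover, almost surely the rescaled second differences of $v-q_{p_\infty}$ converge weakly to $0$ in $L^{3/2}$ of the unit square. Rellich's theorem and uniform integrability give
\[
R^{-2}\,\E\|(I-P_\Lambda)(v_n-q_{p_{R,n}})\|_2=o(1).
\]
It remains to show that $\E|\E[p_{R,n}-p\,|\,\F]|=o(1)$. Fix $R$ and write this quantity as $\E[\Psi_n\cdot(p_{R,n}-p)]$, where $\Psi_n$ is $\F$-measurable and $|\Psi_n|\le1$. Pass to a subsequence along which it tends to its upper limit and the following hold:
\begin{itemize}
\item $\Psi_n\to\Psi$ weakly-$*$ in $L^\infty$, as functions of $\phi|_\Lambda$ modulo affine functions;
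\item $(\Delta v_n(x),\Psi_n\circ\tau_x)_x$ converges in law to a stationary pair $(\Delta v(x),\tilde\Psi_x)_x$.
\end{itemize}
Suppose that $\Lambda$ and $\Lambda+z$ are disjoint. Consider the joint law of the restrictions of $\phi$ to these two boxes, each modulo affine functions. By Lemma \ref{lem:marg}(1), (F3) and Theorem \ref{thm:local}, its density is bounded and converges in $L^1$. Since $\Psi_n\otimes\bar\Psi_n\to\Psi\otimes\bar\Psi$ weakly-$*$, the covariance of $\tilde\Psi_0$ and $\tilde\Psi_z$ equals that of $\Psi$ and $\Psi\circ\tau_z$ under $\bga_s$.

As $\bga_s$ is ergodic, the spatial averages of $\tilde\Psi$ converge to a constant. As $p_\infty$ is invariant, $\E[\tilde\Psi_0\cdot(p_\infty-p)]=0$. Our quantity thus tends to $\E[\tilde\Psi_0\cdot(p_R-p_\infty)]$, whose modulus is at most $\E|p_R-p_\infty|$. This completes Step 1.

\emph{Step 2: a corrector.} Fix small $\beta,\veps>0$. Take $\zeta$ with values in $[0,1]$, equal to $1$ on $B_{(1-2\beta)R}$ and to $0$ off $B_{(1-\beta)R}$, with $|\nabla^j\zeta|\le C(\beta R)^{-j}$ for $j=1,2$. Let $\zeta_{\mathcal C}$ be its mean on an open cluster $\mathcal C$, and define
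\[
g:=w+q_p-\Pi q_p,\qquad Sg(x):=\E_b\Bigl[(I-P_{\mathcal C(x)})\bigl((\zeta-\zeta_{\mathcal C(x)})g\bigr)(x)\Bigr].
\]
Before averaging, $\zeta g-Sg$ equals $\zeta_{\mathcal C}g$ plus an affine function on each open cluster of size at most $n/10$. Hence, on $\Omega_R$,
\begin{equation}\label{eq:tang}
\Delta_e(\zeta g-Sg)=t_e\Delta_eg\quad\text{with }t_e\in[0,1],\qquad\text{whenever }\xi_e\le\delta/2 .
\end{equation}
Here $t_e=0$ unless $e\subset\Lambda^\circ$. Write $DS$ for the derivative of the operator $S$ in $\phi$. The argument for \eqref{eq:Pi1} gives, for any function $g$,
\begin{equation}\label{eq:S}
|Sg(x)|\le\frac{m_x^C}{\beta R}\max|g|,\qquad
|(DS)g(x)|\le m_x^C\max\Bigl(\frac{|\nabla g|}{\beta R}+\frac{|g|}{(\beta R)^2}\Bigr),
\end{equation}
with maxima over the tight cluster of $x$.

We need two cutoffs in $\phi$. Let $\delta'$ be the largest threshold in $[\delta,2\delta]$ for which the event defining $\Omega_R$ holds, with $\delta'=\delta$ if there is none. Put $\theta_1=(\delta'-\delta)/\delta$. This function is $\F$-measurable and $C$-Lipschitz, and it vanishes off $\Omega_R$. By \eqref{eq:tail}, $\P(\theta_1<1)\le CR^2e^{-c\log^2R}$.

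Let $\theta_2=\vartheta(\log(R^{-2}\|w\|_2))$. Here $\vartheta$ decreases from $1$ to $0$ on a bounded interval ending at $\log\veps$, and $|\vartheta'|\le\veps$. By Step 1, $\theta:=\theta_1\theta_2$ tends to $1$ in probability. Also
\begin{equation}\label{eq:theta}
\|w\|_2\le\veps R^2\ \text{ where }\theta_2>0,\qquad\|w\|_2^2\,|D^\circ\theta_2|^2\le\veps^2\langle|D^\circ w|^2\rangle .
\end{equation}
The field $\chi:=\theta(\zeta g-Sg)$ is a corrector, and $|\chi|\le R^C$.

\emph{Step 3: its energy.} Consider the second term of \eqref{eq:A}. Rhombi with $\xi_e>\delta/2$ or $m_x>n/10$ contribute $o(1)$, as in the proof of Lemma \ref{lem:Pi}. For the others, \eqref{eq:tang} gives $\Delta_e(\Pi q_p+\chi)=\theta t_e\Delta_e(q_p+w)$. Their contribution is at most the second term of \eqref{eq:jensen}.

For the first term of \eqref{eq:A}, note that $D\Pi q_p=D^\circ\Pi q_p$ where $\theta\zeta\ne0$. Thus
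\[
D\Pi q_p+D^\circ\chi=\theta\zeta D^\circ w+(1-\theta\zeta)D\Pi q_p+(\zeta g-Sg)D^\circ\theta-\theta S(D^\circ g)-\theta(D^\circ S)g .
\]
The first summand is controlled by the first term of \eqref{eq:jensen}. We bound $\E\langle|\cdot|^2\rangle$ for the other four in turn.
\begin{itemize}
\item By \eqref{eq:Pi1} and \eqref{eq:tail}, the second summand contributes at most $C\beta+o(1)$.
\item On $\Omega_R$ we have $\|\zeta g-Sg\|_2\le C\|w\|_2+(\log R)^C$. By \eqref{eq:theta} and the bound on $\P(\theta_1<1)$, the third contributes at most $C\veps^2+o(1)$. The same bound holds for the last term of \eqref{eq:A}.
\item By \eqref{eq:S}, the fourth contributes at most $(\log R)^C(\beta R)^{-2}=o(1)$.
\item In the fifth, the part of $g$ coming from $q_p-\Pi q_p$ contributes $o(1)$. The function $w$ is orthogonal to affine functions. So the Gagliardo--Nirenberg and Poincar\'e inequalities on a square give
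\[
R^{-2}\|w\|_{9/4}+R^{-1}\|\nabla w\|_{9/4}\le C(R^{-2}\|w\|_2)^{1/3}Y^{2/3}.
\]
By \eqref{eq:S}, \eqref{eq:theta} and H\"older's inequality, $w$ contributes at most
\[C\beta^{-4}\veps^{2/3}\,\E\bigl[\|m^C\|_9\,Y^{4/3}\bigr]\le C\beta^{-4}\veps^{2/3}.\]
\end{itemize}
The triangle inequality gives $\limsup_RA_R(p)^{1/2}\le E^{1/2}+C(\beta+\beta^{-4}\veps^{2/3})^{1/2}$. Letting $\veps\to0$ and then $\beta\to0$ proves \eqref{eq:goal}.

\medskip
\textbf{Limsup inequality:} Let $\Delta h_n$ be slowly varying, and fix $R$. Choose correctors within $1/n$ of the infimum in \eqref{eq:A} for the three basis vectors, and extend linearly to a family $\chi^p$. By the Pythagorean theorem, $\chi^p$ is within $C|p|^2/n$ of the infimum.

Pack $\T_n$ with disjoint boxes $\Lambda_\alpha=z_\alpha+\Lambda$. By averaging over the position of the packing, we can arrange that the uncovered sites carry at most a fraction $CR/n$ of $\En(\Pi h_n)\le C$. Let $p_\alpha=\Delta h_n(z_\alpha)$, let $\chi_\alpha$ be the translate of $\chi^{p_\alpha}$ to $\Lambda_\alpha$, and set
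\[
v_n:=\Pi h_n+\sum_\alpha\chi_\alpha,\qquad L:=D\Pi h_n+\sum_\alpha D^\circ_\alpha\chi_\alpha,
\]
where $D_\alpha^\circ$ is the translate of $D^\circ$. By \eqref{eq:Pi2} and the last term of \eqref{eq:A}, $\E\|v_n-h_n\|^2_{\ell^2}\le C_R$.

The derivatives omitted from $L$ are not controlled by \eqref{eq:A}, but they do not enter $\B$. Indeed, suppose that $(Dv_n-L)_{xy}\ne0$. Then, almost surely, there is an $\alpha$ such that $x\in z_\alpha+\Lambda^\circ$, the site $y$ is in the boundary layer of $\Lambda_\alpha$, and the translate of $\Omega_R$ occurs. No corrector is supported at $y$, and $y$ is not in the tight cluster of $x$. Hence $(Dv_n)_{yx}=L_{yx}=0$. It follows that
\[
\tr(Dv_n\,Dv_n)=\tr(L^2)\le\sum_{x,y}L_{xy}^2 .
\]
On $\Lambda_\alpha$ write $h_n=q_{p_\alpha}(\cdot-z_\alpha)+h_\alpha$, so that $\Delta h_\alpha=\Delta h_n-\Delta h_n(z_\alpha)$. By \eqref{eq:Pi2},
\[
\sum_\alpha\sum_{x\in\Lambda_\alpha}\En_x(\Pi h_\alpha)\le C_R\|\nabla\Delta h_n\|_{\ell^2}^2\to0 .
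\]
Therefore
\[
\B(v_n)\le\sum_\alpha|\Lambda|A_{R,n}(p_\alpha)+o(1)\le\sum_xA_R(\Delta h_n(x))+o(1).
\]
It remains to choose $R$ with $A_R$ close to $a$.

\medskip
\textbf{Identification of the limit:} Proposition \ref{prop:gauss} now applies along the subsequence. Fix $g\in C_c^\infty(\R^2;\R^3)$ and put $g^\veps=\veps g(\veps\,\cdot)$. For fixed $\veps$, the law of $X(g^\veps)$ converges as $n\to\infty$ to its law under $\bga_s$. The Riemann sums $\V_n(g^\veps;a)$ converge to \eqref{eq:plane} as $n\to\infty$ and then $\veps\to0$. If $\veps_n\to0$ slowly enough, then $g^{\veps_n}$ is slowly varying. A diagonal argument proves item (3) with the present matrix $a$.

In particular, $\bga_s$ determines the quartic form $Q(k)\cdot aQ(k)$. The $Q_i$ are a basis of the binary quadratic forms, and their only quadratic relation is $Q_1Q_2+Q_2Q_3+Q_3Q_1=0$. So $\bga_s$ determines $p\cdot ap$ up to a multiple of $p_1p_2+p_2p_3+p_3p_1$. This last form is positive at $p=s$, so it suffices to compute $s\cdot as$.

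Scaling $\phi$ gives $Z_n(\lambda s_n)=\lambda^{N-1}\int\exp(-\sum_eV(\lambda\xi_e))d\phi$. Differentiating the logarithm twice at $\lambda=1$,
\[
N\,s_n\cdot\sigma_n''(s_n)s_n=N-1+\E\sum_e(M\xi_e)^2V(\xi_e)-\Var\sum_eM\xi_eV(\xi_e).
\]
By Lemma \ref{lem:marg}(2), the last two terms are $O(N^2/M)$. Hence $s\cdot as=1$, and $a=a(s)$ depends only on $s$.

It follows that $\sigma_n''(s_n)\to a(s)$ along the full sequence, for every $s_n\to s$. This means that $\sigma_n''\to a$ locally uniformly and that $a$ is continuous. Since $\sigma_n\to\sigma$, we obtain $\sigma\in C^2$ and $\sigma''=a$. Items (2) and (3) are proved, using Lemma \ref{lem:soft} to pass from $\bpi_n$ to $\bmu_n$.

For item (1), \eqref{eq:BL} gives $\E|u_n(x)-u_n(y)|^2\le C|x-y|$. By (F1), $\E|u_n(x)-u_n(y)|^8\le C|x-y|^4$. As $u_n$ has zero spatial mean, Kolmogorov's criterion gives tightness in $C(\T)$. Finally, every finite real linear combination of the real and imaginary parts of the coefficients
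\[
n^{-3}\sum_xe^{-ik\cdot x/n}\phi(x),\qquad k\in2\pi\Z^2\setminus\{0\},
\]
has the form $X(g_n)$ with $g_n$ slowly varying. Since $n^2\hat\Delta(k/n)\to-Q(k)$, \eqref{eq:clt} shows that the Fourier coefficients of any limit point have the joint law prescribed by $\bmu^a$. Lemma \ref{lem:soft} transfers the conclusion to $\bmu_n$.\qed

\end{document}
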